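\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{tikz}

\title[Modular graph forms]
{On modular graph forms and \\ equivariant iterated Eisenstein integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\numberwithin{figure}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eqv}{\mathrm{eqv}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cGL}{\mathcal{G}_{\mathrm{Lie}}}
\newcommand{\MI}{\mathcal{MI}}
\newcommand{\av}[1]{\langle #1\rangle}

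\begin{document}

\begin{abstract}
We prove that modular graph forms and Brown's equivariant iterated Eisenstein
integrals span the same algebra over $\C[(\im\tau)^{\pm1}]$.
This algebra is generated by the integrals attached to one family of
Lie graphs on the punctured torus.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Modular graph forms are real analytic modular forms obtained by integrating
products of Green's functions of a torus, and of their derivatives, over
configuration spaces. They were introduced in \cite{DGGV,DG} to describe
closed string amplitudes in genus one, and they are connected with
single-valued multiple zeta values (cf.\ \cite{Z}), elliptic polylogarithms
(cf.\ \cite{SST}) and Hodge correlators (cf.\ \cite{G}).
They satisfy many relations which are not visible on the graphs.

A second class of real analytic modular forms, the
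{\it equivariant iterated Eisenstein integrals}, was constructed by Brown
\cite{Br1,Br2} without any graphs. These are modular combinations of iterated
integrals of Eisenstein series and of their complex conjugates, and their
structure is governed by a Lie algebra $\mathfrak u$ of derivations of a free
Lie algebra (cf.\ \S\ref{sec:KZB}).
Brown conjectured that his class contains the modular graph forms. Conversely,
the count of independent modular graph forms in \cite{GKS} rests on the
expectation that they exhaust it.
In \cite{GKS} a generating series of modular graph forms is expanded by means of
a differential equation, whose matrices are conjectured to represent
$\mathfrak u$. Brown's conjecture was confirmed on examples of depth two and three
in \cite{D+}, and the conversion is now carried out by an algorithm
(cf.\ \cite{CD}). As far as we know, neither inclusion has been proved in general.

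This paper proves both inclusions with complex coefficients
(Theorem \ref{main theorem}). It follows that modular graph forms make up a
polynomial algebra with generators dual to a basis of $\mathfrak u$, and that
every graph can be traded for the Lie graphs of \S\ref{sec:graphs}.
Low depth terms are computed in \S\ref{sec:examples}.
Brown's conjecture also predicts that the coefficients are single-valued multiple
zeta values. We do not prove this arithmetic refinement.

Our starting point is Furusho's calculation \cite{F} of the
Alekseev--Torossian associator. There, Lie graphs describe the parallel transport
of a flat connection as an automorphism of a free Lie algebra. This automorphism is
identified modulo inner automorphisms, and a normalization then recovers the
conjugating series. We move this argument from Kontsevich's eye to the punctured
torus. The automorphism now compares the parallel transport of the elliptic KZB
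connection with its complex conjugate (Lemmas \ref{lem:Lie} and \ref{lem:inner}).

Several other ideas are borrowed. The closest result to Lemma \ref{lem:Lie} is
Goncharov's description \cite{G} of the real Hodge structure on the fundamental
group of a curve by tree integrals. Single-valued series like the one used there
appear in \cite{BBM,SST}, and flat connections are compared through a gauge
transformation and an automorphism in \cite{DESZ}. Lemma \ref{lem:dense} is standard
in the theory of relative completions. Integrating one point at a time follows
\cite{BL,BPP}, and Lemma \ref{lem:integration} is a Riemann bilinear relation of the
kind used in \cite{KLT,BD}.

\section{The elliptic KZB equation and iterated Eisenstein integrals}\label{sec:KZB}

This section collects the facts needed to define Brown's functions.
For $\tau$ in the upper half plane $\HH$ put
$$\tau_2=\im\tau,\qquad \nu=\pi/\tau_2,\qquad E_\tau=\C/(\Z+\Z\tau).$$
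A function $F$ on $\HH$ is called {\it modular} if there are $r,s\in\Z$ with
$F(\gamma\tau)=(c\tau+d)^r(c\bar\tau+d)^sF(\tau)$ for all
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$.
For instance $\tau_2$ is modular.

Let $\theta$ be the odd Jacobi theta function and let $\xi=\im z/\tau_2$.
Define $g^{(k)}$ and $f^{(k)}$ by
\begin{equation}\label{eq:Kronecker}
\sum_{k\geqslant0}g^{(k)}(z)\alpha^{k-1}
=\frac{\theta'(0)\theta(z+\alpha)}{\theta(z)\theta(\alpha)}
=e^{-2\pi i\xi\alpha}\sum_{k\geqslant0}f^{(k)}(z)\alpha^{k-1}.
\end{equation}
Then $g^{(0)}=f^{(0)}=1$, the $g^{(k)}$ are meromorphic, and the $f^{(k)}$ are
functions on $E_\tau\setminus\{0\}$.

Let $\mathfrak f\subset\C\langle\langle x,y\rangle\rangle$ be the completed free Lie
algebra on $x$ and $y$. Put
$$t=[x,y],\qquad e_k=(\ad x)^k(y),\qquad y'=y+\nu x.$$
A bar on a series or an automorphism conjugates its coefficients.
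Put $\lambda=2\pi\eta(\tau)^2$, where $\eta$ is the Dedekind function, and fix a
holomorphic $\log\lambda$ on $\HH$.
Let $S$ be the solution of the {\it elliptic KZB equation}
$\partial_zS=\sum_{k\geqslant 0} g^{(k)}(z)e_k\,S$ with $S\sim(\lambda z)^t$ at $z=0$.
Then $\widetilde S=e^{2\pi i\xi x}S$ satisfies
\begin{equation}\label{eq:smooth KZB}
d\widetilde S=(V\,dz-\nu x\,d\bar z)\,\widetilde S,\qquad
V=y'+\sum_{k\geqslant1}f^{(k)}(z)e_k ,
\end{equation}
which is an equation on $E_\tau\setminus\{0\}$.
Continuation along a loop $\delta$ multiplies $\widetilde S$ on the right by an element
$\rho_\tau(\delta)\in\exp\mathfrak f$. The two standard loops give
$$A=1+y+\cdots,\qquad B=1+2\pi i\,x+\tau y+\cdots,$$
and the small loop around $0$ gives $e^{2\pi i t}$.

Let $\epsilon_0$ be the derivation $x\mapsto y$, $y\mapsto0$. For $k\geqslant1$ let
$\epsilon_{2k}$ be the derivation of degree $2k$ with $\epsilon_{2k}(x)=e_{2k}$ and
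$\epsilon_{2k}(t)=0$. Let $G_{2k}=\sum'(m+n\tau)^{-2k}$ be the Eisenstein series.

\begin{thm}[\cite{CEE,E}]\label{thm:Enriquez}
For every loop $\delta$ we have
$$2\pi i\,\partial_\tau\rho_\tau(\delta)
=\Bigl(\epsilon_0+\sum_{k\geqslant2}(2k-1)G_{2k}(\tau)\epsilon_{2k}\Bigr)\rho_\tau(\delta).$$
\end{thm}

In these references $S$ is normalized without the factor $\eta^2$, and there is a further
term $G_2\epsilon_2=-G_2\ad t$. Our normalization removes it, because
$2\pi i\,\partial_\tau\log\lambda=-G_2$.

Let $\SL_2(\C)$ act on $\mathfrak f$ through the basis $(-y/2\pi i,\,x)$, so that
$n(\tau)=\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$ acts as
$\exp(-\tau\epsilon_0/2\pi i)$. For $k\geqslant2$ the derivation $\epsilon_{2k}$ is a lowest
weight vector of an irreducible module $\mathfrak v_k$ of dimension $2k-1$.
Let $\mathfrak u$ be the completed Lie algebra of derivations generated by these modules.
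It is not free (cf.\ \cite{P}). Put $U=\exp\mathfrak u$ and
$\mathbf G=U\rtimes\SL_2(\C)$. Fix a solution $J:\HH\to U$ of
$$dJ=\omega J,\qquad
\omega=\frac1{2\pi i}\sum_{k\geqslant2}(2k-1)G_{2k}(\tau)\,
n(\tau)\epsilon_{2k}n(\tau)^{-1}\,d\tau .$$
Its coefficients are iterated Eisenstein integrals. Theorem \ref{thm:Enriquez} says that
\begin{equation}\label{eq:transport}
\rho_\tau=p(\tau)\circ\rho_*,\qquad p(\tau)=n(\tau)^{-1}J(\tau),
\end{equation}
with $\rho_*$ independent of $\tau$.
The modularity of $G_{2k}$ gives $\gamma^*\omega=\gamma\omega\gamma^{-1}$. Hence there is a
homomorphism $\SL_2(\Z)\to\mathbf G$, $\gamma\mapsto m_\gamma\in U\gamma$, such that
\begin{equation}\label{eq:cocycle}
J(\gamma\tau)=\gamma\,J(\tau)\,m_\gamma^{-1}.
\end{equation}

\begin{defn}
Let $\cE$ be the $\C$-algebra of functions on $\HH$ generated by $\tau$ and the
coefficients of $J$. Put $\cK=\cE\cdot\overline{\cE}\,[\tau_2^{-1}]$.
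Let $\cM$ be the span of the modular functions lying in $\cK$.
\end{defn}

By \eqref{eq:transport} the coefficients of $A$ and $B$ lie in $\cE$.

\begin{thm}[\cite{Br2}]\label{thm:Brown}
There are $b\in U$ and an automorphism $\chi$ of $U$, both independent of $\tau$, such that
$J^\eqv=J\,b^{-1}\chi(\overline J)^{-1}$ satisfies
$J^\eqv(\gamma\tau)=\gamma J^\eqv(\tau)\gamma^{-1}$ for all $\gamma\in\SL_2(\Z)$.
\end{thm}

Let $s(\tau)\in\SL_2(\C)$ have the columns $(\bar\tau,1)/(\bar\tau-\tau)$ and $(\tau,1)$, and put
$$\widehat J=s(\tau)^{-1}J^\eqv s(\tau)\in U.$$
Then $\widehat J(\gamma\tau)$ is the conjugate of $\widehat J(\tau)$ by
$\mathrm{diag}((c\tau+d)^{-1},c\tau+d)$, so the coefficients of $\widehat J$ in the basis of
words are modular. Up to powers of $\tau_2$ they are Brown's equivariant iterated
Eisenstein integrals. We write $\MI$ for the algebra which they generate over
$\C[\tau_2^{\pm1}]$.

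\section{Modular graph forms and Lie graphs}\label{sec:graphs}

We now define the graph integrals.
Let $d\mu$ be the Haar probability measure on $E_\tau$. Write $\av{\,\cdot\,}$ and $*$ for the
mean and the convolution with respect to it. For $a,b\geqslant0$ with $a+b\geqslant1$ the
{\it propagator} $P_{a,b}$ is the integrable function with the Fourier series
$$P_{a,b}(z)=\sum_{0\ne p\in\Z+\Z\tau}\frac{e^{\nu(z\bar p-\bar zp)}}{p^a\,\bar p^{\,b}}.$$
Kronecker's formula gives
\begin{equation}\label{eq:propagators}
P_{a,0}=-f^{(a)},\qquad P_{0,b}=(-1)^{b+1}\overline{f^{(b)}},\qquad
P_{a,b}=P_{a,0}*P_{0,b}\qquad(a,b\geqslant1).
\end{equation}
The Green's function of $E_\tau$ is $\nu^{-1}P_{1,1}$. Comparing Fourier coefficients, we see that
every distribution $u$ on $E_\tau$ satisfies
\begin{equation}\label{eq:Green}
u=\av u+\nu^{-1}P_{0,1}*\partial_zu .
\end{equation}

\begin{defn}
Let $\Gamma$ be a directed graph on the vertices $0,1,\dots,m$, in which every edge joins
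two distinct vertices and carries a label $(a_e,b_e)$ as above. Suppose that the edges with
$b_e=0$ contain no cycle and that the edges with $a_e=0$ contain no cycle, directions being
ignored. Put $z_0=0$ and
$$C_\Gamma(\tau)=\int_{E_\tau^m}\ \prod_{e=(i,j)}P_{a_e,b_e}(z_i-z_j)\ d\mu(z_1)\cdots d\mu(z_m).$$
If the integral converges absolutely for all $\tau$, we call $C_\Gamma$ a
{\it modular graph form}. Let $\cG$ be the $\C[\tau_2^{\pm1}]$-span of these functions.
\end{defn}

Each $C_\Gamma$ is modular, with $r=\sum a_e$ and $s=\sum b_e$. Gluing two graphs at the vertex $0$
shows that $\cG$ is an algebra. If all $a_e,b_e\geqslant1$, then the conditions on cycles are empty and
the singularities are at most logarithmic, so convergence is automatic. In particular $\cG$ contains all
the modular graph functions of \cite{DGGV}, for which every label is $(1,1)$.
The excluded cycles are the (anti)holomorphic subgraphs of \cite{DG}. They produce bare
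Eisenstein series, such as $G_4=\av{P_{2,0}^2}$, and are customarily removed by
holomorphic subgraph reduction (cf.\ \cite{DG,GK}).

\begin{defn}
For $k_1,\dots,k_r\geqslant0$ put
$$L(k_1,\dots,k_r)=\int_{E_\tau^r}\ \prod_{i=1}^rf^{(k_i)}(z_i)\prod_{i=1}^{r-1}P_{0,1}(z_i-z_{i+1})\
d\mu(z_1)\cdots d\mu(z_r).$$
Define $L'(k_1,\dots,k_r)$ in the same way, with $f^{(k_1)}$ replaced by its complex conjugate.
Let $\cGL$ be the $\C[\tau_2^{\pm1}]$-algebra generated by all $L$ and $L'$.
\end{defn}

The underlying graph is drawn in Figure \ref{fig:ladder}, where an edge with $k_i=0$ is to be omitted.
It becomes a tree when it is cut open at the ground point $0$. We call it a {\it Lie graph},
by analogy with \cite{F}.

\begin{figure}[h]
\begin{center}
\begin{tikzpicture}
\draw[thick] (-3,2)--(0,2);
\draw[thick,dotted] (0,2)--(2,2);
\draw[thick] (2,2)--(3,2);
\draw[thick] (-3,2)--(0,0) node[midway,left]{$(k_1,0)\ $};
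\draw[thick] (-1,2)--(0,0) node[near start,right]{$(k_2,0)$};
\draw[thick] (3,2)--(0,0) node[midway,right]{$\ (k_r,0)$};
\fill (-3,2) circle (2pt) node[above]{$1$};
\fill (-1,2) circle (2pt) node[above]{$2$};
\fill (3,2) circle (2pt) node[above]{$r$};
\fill (0,0) circle (2pt) node[below]{$0$};
\draw (-2,2) node[above]{$(0,1)$};
\end{tikzpicture}
\caption{The Lie graph of $L(k_1,\dots,k_r)$}
\label{fig:ladder}
\end{center}
\end{figure}

Put $\ell_\emptyset=1$ and $\ell_{k_1,\dots,k_r}=P_{0,1}*(f^{(k_1)}\ell_{k_2,\dots,k_r})$. Then
\begin{equation}\label{eq:ladder}
L(k_1,\dots,k_r)=\av{f^{(k_1)}\ell_{k_2,\dots,k_r}},\qquad
L'(k_1,\dots,k_r)=\av{\overline{f^{(k_1)}}\,\ell_{k_2,\dots,k_r}}.
\end{equation}
The functions $f^{(k)}$ and $P_{0,1}$ are $O(|z|^{-1})$ at $0$, and the convolution of $|z|^{-1}$ with
$|z|^{-1}\,|\log|z||^N$ is $O(|\log|z||^{N+1})$. So all these integrals converge absolutely.
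The conditions on cycles are satisfied, whence $\cGL\subset\cG$.

\section{Main results}\label{sec:main}

We can now compare the algebras of the two previous sections.

\begin{thm}\label{main theorem}
We have
$$\cG=\cGL=\cM=\MI .$$
Moreover, evaluation at $\widehat J$ is an isomorphism
$\mathcal O(U)[\tau_2^{\pm1}]\xrightarrow{\ \sim\ }\cG$, where $\mathcal O(U)$ is the ring of
polynomial functions on $U$.
\end{thm}

Thus every modular graph form is an equivariant iterated Eisenstein integral with complex
coefficients, and conversely. The algebra $\cG$ is a polynomial algebra over $\C[\tau_2^{\pm1}]$ whose
generators are dual to a basis of $\mathfrak u$.

\begin{proof}
We show in turn that $\cM=\MI$, that $\cM\subset\cGL$, and that $\cG\subset\cM$.
Since $\cGL\subset\cG$, this gives all the equalities.

\begin{lem}\label{lem:dense}
The elements $m_\gamma$ are Zariski dense in $\mathbf G$.
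\end{lem}

\begin{proof}
We work modulo a fixed high degree. The Zariski closure $H$ of the $m_\gamma$ maps onto $\SL_2(\C)$.
It suffices to show that $H\cap U$ maps onto $U^{\mathrm{ab}}$, which is a sum of pairwise non-isomorphic
irreducible modules $\mathfrak v_k$. The image is a submodule. If it is proper, then it projects to zero
in some $\mathfrak v_k$. The image of $H$ in $\mathfrak v_k\rtimes\SL_2(\C)$ is then the graph of an
algebraic cocycle of $\SL_2(\C)$, and such a cocycle is a coboundary.
By \eqref{eq:cocycle} the $\mathfrak v_k$-component of $\omega$ has a primitive $v$ with
$v(\gamma\tau)=\gamma v(\tau)$. Take $\gamma=n(1)$ and the component along the lowest weight vector.
We find that a primitive of $G_{2k}$ is periodic. This is impossible, because the constant term of
$G_{2k}$ is not zero.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $R$ be a vector space spanned by modular functions. Then every modular function in
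$R\cdot\cE$ lies in $R$.
\end{lem}

\begin{proof}
Let $F=\sum_jF_j\,Q_j(\tau,J(\tau))$ be modular of weight $(r,s)$, where $F_j\in R$ is modular of weight
$(r_j,s_j)$ and $Q_j$ is a polynomial on $\C\times U$. Fix $\tau$. By \eqref{eq:cocycle}, the equality
\begin{equation}\label{eq:rigid}
F(\tau)=\sum_jF_j(\tau)\,(c\tau+d)^{r_j-r}(c\bar\tau+d)^{s_j-s}\,
Q_j\bigl(\gamma\tau,\ \gamma J(\tau)m^{-1}\bigr)
\end{equation}
holds for every $m=m_\gamma$. Regard the right hand side as a rational function of $m\in\mathbf G$,
with $\gamma$ the image of $m$ in $\SL_2(\C)$. By Lemma \ref{lem:dense}, \eqref{eq:rigid} holds whenever
$(c\tau+d)(c\bar\tau+d)\neq0$. Take $m=p(\tau)$, so that $\gamma=n(-\tau)$. We obtain
$F=\sum_jQ_j(0,1)F_j$.
\end{proof}

Clearly $\MI\subset\cM$. The formula of Theorem \ref{thm:Brown} can be solved for $\overline J$, and
$\bar\tau=\tau-2i\tau_2$. Hence $\cK\subset\MI\cdot\cE$, and Lemma \ref{lem:rigid} gives $\cM=\MI$.

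If a polynomial $Q$ satisfies $Q(\tau,J(\tau))=0$ on $\HH$, then by the same density argument
$Q(\gamma\tau,\gamma J(\tau)m^{-1})=0$ for all $m$ with $c\tau+d\ne0$. So $Q=0$.
A real analytic identity remains valid when $\tau$ and $\bar\tau$ are made independent. Therefore
$(\tau,\bar\tau,J,\overline J)$ has Zariski dense image in $\C^2\times U^2$. When the other three entries are
fixed, $J\mapsto\widehat J$ is a bijection of $U$. Hence $(\tau_2,\widehat J)$ has Zariski dense image in
$\C\times U$, and $\mathcal O(U)[\tau_2^{\pm1}]\to\MI$ is an isomorphism.

\medskip
We turn to the inclusion $\cM\subset\cGL$.
The linear terms of $\log A$ and $\log B$ are independent, and so are their conjugates. Hence there is a
unique automorphism $\phi=\phi_\tau$ of $\mathfrak f$ such that
$$\phi\bigl(\overline{\rho_\tau(\delta)}\bigr)=\rho_\tau(\delta)\quad\text{for all loops }\delta .$$
We extend it to $\C\langle\langle x,y\rangle\rangle$. Its linear part is $x\mapsto-\nu^{-1}y'$, $y\mapsto y$.
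The small loop shows that $\phi(t)=-t$. By \eqref{eq:transport},
\begin{equation}\label{eq:phi}
\phi=p(\tau)\,\kappa\,\overline{p(\tau)}^{\,-1}
\end{equation}
for an automorphism $\kappa$ independent of $\tau$.

Lie graphs compute $\phi$ up to an inner automorphism.

\begin{lem}\label{lem:Lie}
There is a series $\Theta\in\C\langle\langle x,y\rangle\rangle$, depending on $\tau$ and with constant term $1$,
such that the automorphism $\psi=\Theta^{-1}\phi(\,\cdot\,)\Theta$ has all its coefficients in $\cGL$.
\end{lem}

\begin{proof}
The series $\Lambda^\circ=\widetilde S\cdot\phi(\overline{\widetilde S})^{-1}$ is single-valued on
$E_\tau\setminus\{0\}$, by the definition of $\phi$. Its coefficients grow at most like powers of $\log|z|$ at $0$.
Put $\Theta=\av{\Lambda^\circ}^{-1}$ and $\Lambda=\Lambda^\circ\Theta$, so that $\av\Lambda=1$.
By \eqref{eq:smooth KZB},
$$\partial_z\Lambda=V\Lambda+\nu\Lambda\psi(x),\qquad
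\partial_{\bar z}\Lambda=-\nu x\Lambda-\Lambda\psi(\overline V).$$
Because of the logarithmic growth, these equations hold as distributions on all of $E_\tau$.
We take the mean of both, and we apply \eqref{eq:Green} to the first. This gives
\begin{align}
\psi(x)&=-\nu^{-1}\av{V\Lambda},\label{eq:psi x}\\
\psi(y')&=-\nu x-\sum_{k\geqslant1}\av{\overline{f^{(k)}}\Lambda}\,\psi(e_k),\label{eq:psi y}\\
\Lambda&=1+\nu^{-1}P_{0,1}*\bigl(V\Lambda+\nu\Lambda\psi(x)\bigr).\label{eq:Lambda}
\end{align}
Neither $V$ nor $\psi(x)$ has a constant term. So \eqref{eq:psi x} and \eqref{eq:Lambda} express the parts of
degree $n$ of $\psi(x)$ and $\Lambda$ through the parts of $\Lambda$ of lower degree.
By induction and \eqref{eq:ladder}, the coefficients of $\psi(x)$ lie in $\cGL$, and those of $\Lambda$ are
$\cGL$-linear combinations of the functions $\ell_{k_1,\dots,k_r}$.
For $k\geqslant1$, the part of degree at most $n$ of $\psi(e_k)$ involves $\psi(y)$ only in degrees less than $n$.
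So \eqref{eq:psi y} shows, again by induction, that the coefficients of $\psi(y)$ lie in $\cGL$.
\end{proof}

Next we remove the inner automorphism. A subscript $n$ denotes the part of degree $n$.

\begin{lem}\label{lem:inner}
The coefficients of $\Theta$, and hence those of $\phi$, lie in $\cGL$.
\end{lem}

\begin{proof}
We first treat $\phi(y)_3$. Elements of $\mathfrak u$ raise the degree by at least $4$. So by \eqref{eq:phi} the
coefficients of $\phi(y)_3$ are polynomials in $\tau$ and $\bar\tau$.
The shift $\tau\mapsto\tau+1$ preserves \eqref{eq:smooth KZB} and changes $\lambda$ by a phase. It therefore
conjugates the monodromy by $e^{i\sigma t}$ for some real $\sigma$. Since $\phi(t)=-t$, it does not change $\phi$.
Thus the coefficients of $\phi(y)_3$ are polynomials in $\tau_2$, and they lie in $\cGL$.

Now suppose that $\Theta_1,\dots,\Theta_{n-1}$ have coefficients in $\cGL$. We have
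$$t\,\Theta+\Theta\,\psi(t)=0,\qquad \phi(y)=\Theta\,\psi(y)\,\Theta^{-1}.$$
The parts of degree $n+2$ and $n+1$ respectively show that $[t,\Theta_n]$ and $\phi(y)_{n+1}-[\Theta_n,y]$ have
coefficients in $\cGL$. Let $\varpi$ be any linear form on the space of functions on $\HH$ which vanishes on $\cGL$.
Apply it to the coefficients and put $u=\varpi(\Theta_n)$. Then
$$[t,u]=0,\qquad [u,y]=\varpi\bigl(\phi(y)_{n+1}\bigr).$$
The centralizer of $t$ in $\C\langle x,y\rangle$ is $\C[t]$ (cf.\ \cite{Be}). So $u=0$ if $n$ is odd, and $u\in\C t^k$ if
$n=2k$. If $k=1$, then $[u,y]=0$ by the first paragraph, whence $u=0$.
If $k\geqslant2$, then $[u,y]$ is a Lie element. But $[t^k,y]$ is not primitive, since its coproduct has the
component $k\,t^{k-1}\otimes[t,y]$ in bidegree $(2k-2,3)$. So again $u=0$.
As $\varpi$ was arbitrary, $\Theta_n$ has coefficients in $\cGL$.
\end{proof}

The linear part of $\phi$ has determinant $-1$, so $\phi^{-1}$ also has coefficients in $\cGL$. By \eqref{eq:phi} we have
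$\overline p=\phi^{-1}p\,\kappa$. Hence $\cK\subset\cGL\cdot\cE$, and Lemma \ref{lem:rigid} gives $\cM\subset\cGL$.

\medskip
It remains to prove $\cG\subset\cM$. Since modular graph forms are modular, we only need to show that they lie in $\cK$.

Put $z_0=0$. Let $X_m$ be the space of all $(z_1,\dots,z_m,\tau)$ such that $z_0,\dots,z_m$ are distinct points of $E_\tau$.
Let $\widetilde X_m$ be its universal cover. Let $\mathfrak t_m$ be the reduced elliptic braid Lie algebra of $m+1$ points
from \cite{CEE}, with the sign of the generators $y_i$ reversed. It is generated by elements $x_i,y_i$ of degree $1$ and
$t_{ij}=t_{ji}$ of degree $2$, and $[x_i,y_i]=\sum_{j\ne i}t_{ij}$. We use the following known facts on the KZB system
\begin{equation}\label{eq:KZB m}
\partial_{z_i}S=\Bigl(y_i+\sum_{j\neq i}\sum_{k\geqslant1}g^{(k)}(z_i-z_j)(\ad x_i)^{k-1}(t_{ij})\Bigr)S
\qquad(1\leqslant i\leqslant m),
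\end{equation}
for which we refer to \cite{CEE,E}.
\begin{enumerate}
\item[(a)] The system is integrable. Each parenthesized ordering of $\{0,\dots,m\}$ singles out a group-like solution,
by its asymptotics when the points collapse at the corresponding nested scales. We measure the differences by
$\lambda(z_i-z_j)$. This multiplies the usual solutions on the right by $\lambda^{\sum_{i<j} t_{ij}}$ and matches our
normalization of $A$ and $B$.
\item[(b)] These solutions and their deck transforms differ from one another by left factors $e^{2\pi i\sum n_jx_j}$ with
$n_j\in\Z$, and by right factors. Each right factor is a product of images of the KZ-associator, $e^{\pi i t}$, $A$, $B$ and
their inverses under homomorphisms independent of $\tau$. In particular its coefficients lie in $\cE$.
\item[(c)] The elements $x_m,y_m,t_{m1},\dots,t_{m,m-1}$ generate a free Lie subalgebra of $\mathfrak t_m$.
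\end{enumerate}
Statement (c) follows from the formality theorem of \cite{CEE}. Indeed, the fibration $X_m\to X_{m-1}$ splits, and the base acts
unipotently on the homology of the fibre. So the Malcev completion of the free fundamental group of the fibre injects into that of $X_m$.

Let $S_m$ be one of the solutions in (a), and let $\cH_m$ be the $\cE$-span of its coefficients. This is an algebra of holomorphic
functions on $\widetilde X_m$, because $S_m$ is group-like. By (b) it does not depend on the choice, and it is stable under deck
transformations. We have $\cH_0=\cE$, and forgetting the point $z_m$ gives $\cH_{m-1}\subset\cH_m$. Put
$\cK_m=\cH_m\cdot\overline{\cH_m}\,[\tau_2^{-1}]$.

\begin{lem}\label{lem:closure}
Let $h\in\cH_m$ and $0\leqslant j<m$.
\begin{enumerate}
\item Near $z_m=z_j$, on any sheet, $h$ is a polynomial in $\log w$, where $w=\lambda(z_m-z_j)$. Its coefficients are holomorphic at
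$w=0$, and their values there lie in $\cH_{m-1}$.
\item For every $k\geqslant0$ there is $H\in\cH_m$ with $\partial_{z_m}H=g^{(k)}(z_m-z_j)\,h$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\iota_j:\mathfrak t_{m-1}\to\mathfrak t_m$ be the homomorphism which doubles the point $j$.
The system \eqref{eq:KZB m} has a logarithmic pole along $z_m=z_j$. Its residue $t_{mj}$ commutes with the image of $\iota_j$, and its
regular part restricts to the image under $\iota_j$ of the system for $m-1$. So there is a solution
$(1+O(w))\,w^{t_{mj}}\,\iota_j(S_{m-1})$ with $O(w)$ holomorphic. It is the solution in (a) for the ordering in which $j$ is replaced by
$(j\,m)$. The claim follows from (b).

(2) Choose $S_m$ to be this solution for $j=0$, and put $Q=S_m\,\iota_0(S_{m-1})^{-1}$. Then $\cH_m$ is spanned over $\cH_{m-1}$ by the
coefficients of $Q$. The series $Q$ solves the $m$-th equation of \eqref{eq:KZB m}, and $Q\sim(\lambda z_m)^{t_{m0}}$ at $z_m=0$.
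By (c) and Lazard elimination, the elements $y_m$ and $(\ad x_m)^{k}(t_{mj})$, for $k\geqslant0$ and $0\leqslant j<m$, generate a free
associative algebra. So the coefficients of $Q$ span the space of all regularized iterated integrals, from $0$ to $z_m$, of the forms
$g^{(k)}(z-z_j)\,dz$. This space is closed under the required integrations.
\end{proof}

We refer to the value at $w=0$ of the coefficient of $(\log w)^0$ in (1) as the {\it constant term} of $h$ at $z_j$.

\begin{lem}\label{lem:integration}
Let $N$ be a $\cK_{m-1}$-module of real analytic functions on $\widetilde X_{m-1}$. Let $u$ be a function on $X_m$ whose lift to
$\widetilde X_m$ is a finite sum of terms
$$n\cdot h\,g^{(k)}(z_m-z_i)\cdot\overline{h'\,g^{(l)}(z_m-z_j)}\qquad(n\in N,\ \ h,h'\in\cH_m).$$
Remove from $E_\tau$ the discs $|\lambda(z_m-z_j)|<\varepsilon$ for $0\leqslant j<m$. Then the integral of $u\,d\mu(z_m)$ over what remains is
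$\sum_an_a(\log\varepsilon)^a+o(1)$, where the sum is finite and $n_a\in N$.
\end{lem}

\begin{proof}
Let $d$ be the differential along the fibre. By Lemma \ref{lem:closure}(2) we have $u\,d\mu=d\beta$ on the universal cover of the fibre, with
\begin{equation}\label{eq:beta}
\beta=\sum_\alpha n_\alpha H_\alpha\,d\overline{H'_\alpha}\qquad(n_\alpha\in N,\ \ H_\alpha,H'_\alpha\in\cH_m).
\end{equation}
Let the base point vary in a small open set. Cut $E_\tau$ along two loops at $z_0$ and along arcs from $z_0$ to the other $z_j$, so that a
disc remains. We may assume that near each puncture every cut is a ray on which $\arg w$ is constant and independent of the base point.
By Stokes' theorem our integral is the integral of $\beta$ over a boundary, which consists of small circular arcs and of two copies of each cut.

On a circular arc we have $\log w=\log\varepsilon+i\vartheta$, with $\vartheta$ running between two constants. By Lemma \ref{lem:closure}(1) its
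contribution has the asserted form.

The two copies of a cut differ by a deck transformation $\delta$ of the fibre. Together they contribute the integral of
$\beta-\delta^*\beta$ along the cut. This form is again of the shape \eqref{eq:beta}, and we reuse that notation for it.
It is closed, because $u$ is single-valued. Thus $\sum n_\alpha\,dH_\alpha\wedge d\overline{H'_\alpha}=0$.
Making the holomorphic and the antiholomorphic variable independent, we see that
$\sum n_\alpha H_\alpha(z)\,d\overline{H'_\alpha(z')}$ does not depend on $z$.
So we may replace each $H_\alpha$ by its constant term $c_\alpha\in\cH_{m-1}$ at one puncture. Therefore
$$\beta-\delta^*\beta=d\Bigl(\sum_\alpha n_\alpha c_\alpha\overline{H'_\alpha}\Bigr).$$
Evaluating at the two ends of the cut by Lemma \ref{lem:closure}(1), we again get a contribution of the asserted form.

The coefficients $n_a$ found on overlapping open sets agree, since the expansion is unique. They are real analytic, so the same elements of
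$N$ serve on all of $\widetilde X_{m-1}$.
\end{proof}

We call $n_0$ the {\it regularized integral} of $u$. It descends to $X_{m-1}$, and it equals the ordinary integral on every fibre where the
latter converges absolutely.

We first apply this to the propagators. Let $a,b\geqslant1$. By \eqref{eq:Kronecker}, $f^{(k)}(z_i-z_j)$ is a combination of the functions
$g^{(l)}(z_i-z_j)$ whose coefficients are polynomials in $\im(z_i-z_j)/\tau_2\in\cK_m$.
So \eqref{eq:propagators} and Lemma \ref{lem:integration}, with $m=2$ and $N=\cK_1$, show that $P_{a,b}(z_1)\in\cK_1$.
Now $\cH_1$ is spanned over $\cE$ by the regularized iterated integrals of the forms $g^{(k)}(z)\,dz$.
For $i>j$, their values at $z_i-z_j$ are obtained by repeatedly taking a primitive in $z_i$ and subtracting its constant term at $z_j$.
By Lemma \ref{lem:closure} these values lie in $\cH_i$. Since $P_{a,b}$ is even or odd, we conclude that
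$$P_{a,b}(z_i-z_j)\in\cK_m\qquad(a,b\geqslant1,\ \ i\neq j).$$

Let $\Omega_m$ be the $\C$-span of the products $\prod g^{(k_e)}(z_i-z_j)$ taken over the edges $e=(i,j)$ of a forest on $\{0,\dots,m\}$.
Put $N_m=\cK_m\cdot\Omega_m\cdot\overline{\Omega_m}$. By the conditions on cycles, the integrand of $C_\Gamma$ lies in $N_m$.

For $i\ne j$, Fay's identity (cf.\ \cite{BL}) expresses $g^{(k)}(z_m-z_i)\,g^{(l)}(z_m-z_j)$ as a linear combination of the products
$$g^{(a)}(z_m-z_i)\,g^{(b)}(z_i-z_j)\quad\text{and}\quad g^{(a)}(z_m-z_j)\,g^{(b)}(z_i-z_j).$$
This replacement turns a forest into forests in which the vertex $m$ has smaller valency. Hence
$\Omega_m\subset\sum_{k,j}g^{(k)}(z_m-z_j)\,\Omega_{m-1}$.
By Lemma \ref{lem:integration}, regularized integration over $z_m$ therefore takes single-valued elements of $N_m$ to single-valued elements
of $N_{m-1}$. We apply it $m$ times to the integrand of $C_\Gamma$. By absolute convergence and Fubini's theorem, each step agrees almost
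everywhere with ordinary integration. Thus $C_\Gamma\in N_0=\cK$, and Theorem \ref{main theorem} follows.
\end{proof}

\section{Examples in depth 1 and 2}\label{sec:examples}

We illustrate the generators of $\cG$ and the recursion of Lemma \ref{lem:Lie}.
By the depth of a Lie graph we mean its number of loops. Put $E_{a,b}=\sum'p^{-a}\bar p^{-b}$, where $p$ runs over the nonzero points of
$\Z+\Z\tau$. We write $0^j$ for a string of $j$ zeros.

\medskip
{\it Depth $1$ case}: The Lie graphs with one loop give non-holomorphic Eisenstein series:
$$L(k,0^{b-1},l)=(-1)^kE_{k+l,\,b}\qquad(k,l,b\geqslant1).$$

\begin{eg}
Equations \eqref{eq:psi x} and \eqref{eq:Lambda} give $\Lambda_1=0$ and
$$\Lambda_2=-\nu^{-1}P_{1,1}\,t,\qquad
\Lambda_3=-\nu^{-1}P_{2,1}\,e_2-\nu^{-2}P_{1,2}\,[y',t].$$
Therefore, modulo terms of degree at least $6$,
$$\psi(x)\equiv-\nu^{-1}y'+\nu^{-2}E_{3,1}\,[t,e_2]
+\tfrac12\nu^{-3}E_{2,2}\bigl([t,[y',t]]+[y',t^2]\bigr).$$
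The last term is not a Lie element. It is an inner contribution of the kind removed in Lemma \ref{lem:inner}, and it comes from the term
$-\frac12\nu^{-2}E_{2,2}\,t^2$ of $\Theta$. This agrees with the definition of $\Theta$: the series $\Lambda^\circ$ contains the term
$\frac12(\nu^{-1}P_{1,1})^2t^2$, and $\av{P_{1,1}^2}=E_{2,2}$.
\end{eg}

{\it Depth $2$ case}: The Lie graphs with two loops give double lattice sums.

\begin{eg}
Let $k_1,k_2,k_3,b_1,b_2\geqslant1$, with $k_1+b_1\geqslant3$ and $k_3+b_2\geqslant3$. Then
$$L(k_1,0^{b_1-1},k_2,0^{b_2-1},k_3)
=(-1)^{k_1+1}\sum_{\substack{p,q\neq0\\ p\neq q}}
\frac{1}{p^{k_1}\bar p^{\,b_1}\,(p-q)^{k_2}\,q^{k_3}\bar q^{\,b_2}} .$$
\end{eg}

By Theorem \ref{main theorem}, the modular graph function of an arbitrary graph, planar or not, is a polynomial in $\tau_2^{\pm1}$ and the
functions $L$ and $L'$. Conversely, these functions account for every equivariant iterated Eisenstein integral. So the relations in
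$\mathfrak u$ are the only reason why some iterated Eisenstein integrals are missing from modular graph forms, as expected in \cite{GKS}.

Brown's algebra is defined over the ring of single-valued multiple zeta values. His conjecture in its arithmetic form asks that suitably
normalized modular graph forms have coefficients in that ring, which would imply the conjecture of \cite{DGGV,Z} on their expansions at the cusp.
Our proof works over $\C$ throughout and does not identify these constants.

\begin{thebibliography}{DGGV}

\bibitem[BPP]{BPP}
Banks, P., Panzer, E. and Pym, B.,
{\it Multiple zeta values in deformation quantization},
Invent. Math. {\bf 222} (2020), 79--159.

\bibitem[BBM]{BBM}
Baune, K., Broedel, J. and Moeckli, Y.,
{\it A construction of single-valued elliptic polylogarithms}, preprint (2025).

\bibitem[Be]{Be}
Bergman, G. M.,
{\it Centralizers in free associative algebras},
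Trans. Amer. Math. Soc. {\bf 137} (1969), 327--344.

\bibitem[Br1]{Br1}
Brown, F.,
{\it A class of non-holomorphic modular forms I},
Res. Math. Sci. {\bf 5} (2018), Paper No. 7.

\bibitem[Br2]{Br2}
Brown, F.,
{\it A class of non-holomorphic modular forms II: equivariant iterated Eisenstein integrals},
Forum Math. Sigma {\bf 8} (2020), e31.

\bibitem[BD]{BD}
Brown, F. and Dupont, C.,
{\it Single-valued integration and double copy},
J. Reine Angew. Math. {\bf 775} (2021), 145--196.

\bibitem[BL]{BL}
Brown, F. and Levin, A.,
{\it Multiple elliptic polylogarithms}, preprint {\tt arXiv:1110.6917}.

\bibitem[CEE]{CEE}
Calaque, D., Enriquez, B. and Etingof, P.,
{\it Universal KZB equations: the elliptic case},
Algebra, arithmetic, and geometry, Vol. I, 165--266, Progr. Math. {\bf 269}, Birkh\"auser, 2009.

\bibitem[CD]{CD}
Claasen, E. and Doroudiani, M.,
{\it Five-point type IIB string amplitudes at one loop}, preprint {\tt arXiv:2602.19979}.

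\bibitem[DESZ]{DESZ}
D'Hoker, E., Enriquez, B., Schlotterer, O. and Zerbini, F.,
{\it Relating flat connections and polylogarithms on higher genus Riemann surfaces}, preprint (2025).

\bibitem[DG]{DG}
D'Hoker, E. and Green, M. B.,
{\it Identities between modular graph forms},
J. Number Theory {\bf 189} (2018), 25--80.

\bibitem[DGGV]{DGGV}
D'Hoker, E., Green, M. B., G\"urdo\u{g}an, \"O. and Vanhove, P.,
{\it Modular graph functions},
Commun. Number Theory Phys. {\bf 11} (2017), 165--218.

\bibitem[D+]{D+}
Dorigoni, D., Doroudiani, M., Drewitt, J., Hidding, M., Kleinschmidt, A., Matthes, N., Schlotterer, O. and Verbeek, B.,
{\it Modular graph forms from equivariant iterated Eisenstein integrals},
J. High Energy Phys. {\bf 12} (2022), 162.

\bibitem[E]{E}
Enriquez, B.,
{\it Elliptic associators}, Selecta Math. {\bf 20} (2014), 491--584.

\bibitem[F]{F}
Furusho, H.,
{\it On the coefficients of the Alekseev--Torossian associator},
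J. Algebra {\bf 506} (2018), 364--378.

\bibitem[GK]{GK}
Gerken, J. E. and Kaidi, J.,
{\it Holomorphic subgraph reduction of higher-point modular graph forms},
J. High Energy Phys. {\bf 01} (2019), 131.

\bibitem[GKS]{GKS}
Gerken, J. E., Kleinschmidt, A. and Schlotterer, O.,
{\it Generating series of all modular graph forms from iterated Eisenstein integrals},
J. High Energy Phys. {\bf 07} (2020), 190.

\bibitem[G]{G}
Goncharov, A. B.,
{\it Hodge correlators}, J. Reine Angew. Math. {\bf 748} (2019), 1--138.

\bibitem[KLT]{KLT}
Kawai, H., Lewellen, D. C. and Tye, S.-H. H.,
{\it A relation between tree amplitudes of closed and open strings},
Nuclear Phys. B {\bf 269} (1986), 1--23.

\bibitem[P]{P}
Pollack, A.,
{\it Relations between derivations arising from modular forms},
undergraduate thesis, Duke University, 2009.

\bibitem[SST]{SST}
Schlotterer, O., Sohnle, Y. and Tao, Y.-X.,
{\it Elliptic modular graph forms, equivariant iterated integrals and single-valued elliptic polylogarithms},
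preprint (2025).

\bibitem[Z]{Z}
Zerbini, F.,
{\it Single-valued multiple zeta values in genus 1 superstring amplitudes},
Commun. Number Theory Phys. {\bf 10} (2016), 703--737.

\end{thebibliography}
\end{document}
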